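\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\HR}{\mathbb{H}^2\times\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The conformal types of complete minimal surfaces in $\HR$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Runge approximation theorems for conformal minimal immersions in $\HR$. Every open Riemann surface is a minimal surface of $\HR$ that projects properly to $\HH^2$, every finitely punctured compact Riemann surface is a complete minimal surface of finite total curvature, and every bordered Riemann surface is a complete bounded minimal surface.
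\end{abstract}

\section{Introduction}

The first complete bounded minimal surface in Euclidean space was constructed by Nadirashvili~\cite{Na}. Approximation methods have since shown that the conformal structure of a minimal surface in $\R^3$ can be prescribed. This is so for surfaces that project properly to a plane~\cite{AL}, for complete surfaces of finite total curvature~\cite{Pi,Lo}, and for complete bounded surfaces~\cite{ADFL}. In this paper we obtain these three theorems in $\HR$.

Much of the theory in $\HR$ rests on the Scherk graphs over ideal polygons. Collin and Rosenberg~\cite{CR} used them to produce an entire minimal graph conformal to $\C$, and hence a harmonic diffeomorphism from $\C$ onto $\HH^2$, contrary to a conjecture of Schoen and Yau. Espinar, Rodr\'{\i}guez and Rosenberg~\cite{ERR} used them to find the optimal bound for the extrinsic curvature of an entire minimal graph. In particular, a piece of minimal surface with large curvature is not a limit of entire graphs. The Scherk graphs have finite total curvature, and Hauswirth and Rosenberg~\cite{HR} proved that every complete minimal surface with this property is conformally a finitely punctured compact surface. Other examples of finite total curvature appear in~\cite{MoR,MMR}; see~\cite{CIR} for recent work. Properly embedded minimal surfaces of arbitrary topology are constructed in~\cite{MR,Co}. These constructions do not prescribe the conformal structure.

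We show that no local or conformal obstruction remains when graphs are replaced by immersions. Let $X$ be a conformal minimal immersion in $\HR$, defined near a compact Runge subset $K$ of an open Riemann surface $M$. Then $X$ is a uniform limit on $K$ of:
\begin{itemize}
\item conformal minimal immersions of $M$ whose projection to $\HH^2$ is proper (Theorem~\ref{th:proper});
\item complete conformal minimal immersions of $M$ with finite total curvature, if $M$ is a finitely punctured compact surface (Theorem~\ref{th:ftc});
\item continuous maps of $K$ that are complete conformal minimal immersions of its interior, if $K$ is a bordered surface (Theorem~\ref{th:cy}).
\end{itemize}
By the first result, every open Riemann surface admits a proper harmonic map to $\HH^2$. The second is the converse of the theorem in~\cite{HR}. The third solves the immersed Calabi--Yau problem in $\HR$. As far as we know, all three are new. We make no claim about embeddedness.

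From the Euclidean theory~\cite{AF,ADFL,AFL} we borrow two ideas: correcting periods with a finite dimensional family, and attaching rapidly turning disks along the boundary. The new difficulty is that a minimal surface in $\HR$ is not given by holomorphic data alone. One also needs a solution $w$ of a semilinear elliptic equation, and $w$ depends on the data on the whole surface. Runge's theorem gives no control of the data outside $K$, so it gives no control of $w$, even on $K$.

We overcome this with the property that makes a Scherk graph asymptotic to vertical planes: where the holomorphic data are large, they determine $w$ up to an exponentially small error. We make the data large along a curve surrounding $K$, in such a way that they force on $w$ the values it already has there. Nothing that happens beyond this curve can then disturb the surface on $K$.

\section{Weierstrass data of minimal surfaces in $\HR$}

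Throughout, $M$ is a connected open Riemann surface. A \emph{domain} is a compact connected subsurface with real analytic boundary. ``Near $K$'' means on some neighborhood of $K$. A compact set is \emph{Runge} if no component of its complement is relatively compact.

We use the Runge--Mergelyan theorem in the following form~\cite[Chapter 1]{AFL}. Let $S$ be a Runge set that is a finite union of domains and smooth arcs. A function continuous on $S$ and holomorphic in its interior is a uniform limit of holomorphic functions on $M$, and the values of these functions at finitely many points outside $S$ can be prescribed. A family of functions that depends continuously on a compact parameter can be approximated by a continuous family; it suffices to use a partition of unity in the parameter.

Consider the disk model of $\HH^2$. Let $O=(0,0)\in\HR$, and let $\G=PSU(1,1)\times\R$, acting by isometries on $\HR$. Fix a holomorphic $1$-form $\theta$ without zeros on $M$, and denote by $\Delta$ the Laplacian of $|\theta|^2$.

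\begin{definition}
{\rm Weierstrass data} on an open set $U\subset M$ are a triple $(a,b,w)$, where $a,b$ are holomorphic functions and $w$ is a real solution of
\begin{equation}\label{eq:w}
\Delta w=|a|^4e^{2w}-|b|^4e^{-2w}.
\end{equation}
\end{definition}

This is a form of the usual description of harmonic maps to $\HH^2$, cf.~\cite{SY,HST}. To such a triple we associate
\[
\tau=a^2e^{w}\theta-\overline{b^2e^{-w}\theta},\qquad \varpi=*dw,\qquad
\Psi=\left(\frac12\begin{pmatrix} i\varpi&\tau\\ \bar\tau&-i\varpi\end{pmatrix},\ 2\re(ab\,\theta)\right).
\]
Each of the two summands of $\tau$ is annihilated by $d+i\varpi\wedge$, and \eqref{eq:w} says that $d\varpi=\frac i2\tau\wedge\bar\tau$. Hence $\Psi$ is a flat connection with values in the Lie algebra of $\G$. On the universal cover of $U$ there is a \emph{frame} $F$, with values in $\G$, such that $F^{-1}dF=\Psi$. Put $X=F\cdot O=(f,h)$. In the frame $F$ we have $df=\tau$, with connection form $\varpi$, and $dh=2\re(ab\,\theta)$. So $X$ is harmonic and conformal, with induced metric
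\[
\lambda^2|\theta|^2,\qquad \lambda=|a|^2e^w+|b|^2e^{-w}.
\]
Its branch points are the common zeros of $a$ and $b$. The \emph{periods} of the data are the holonomies of $\Psi$ along closed curves. If they are trivial, $F$ and $X$ are defined on $U$.

Let $g$ be holomorphic and without zeros. The substitutions
\begin{equation}\label{eq:gauge}
(a,b,w)\mapsto(ga,\,b/g,\,w-2\log|g|),\qquad (\theta,b,w)\mapsto(g\theta,\,b/g,\,w-\log|g|)
\end{equation}
rotate the frame about the vertical direction and do not change $X$. In particular we may compute with $\theta=dz$ wherever there is a coordinate $z$.

\begin{lemma}
Every conformal minimal immersion $X=(f,h):U\to\HR$ is given by Weierstrass data with trivial periods.
\end{lemma}
\begin{proof}
We may assume $U$ connected. The pullback connection makes $f^*T\HH^2$ a holomorphic line bundle, which is trivial because $U$ is open. Let $e^w$ be the length of a holomorphic section without zeros. In the corresponding unit frame the connection form is $*dw$. As $f$ and $h$ are harmonic,
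\[
df=Pe^w\theta-\overline{Qe^{-w}\theta},\qquad dh=2\re(R\,\theta),
\]
with $P,Q,R$ holomorphic. As $X$ is a conformal immersion, $PQ=R^2$ and $P,Q$ have no common zero. If $P\not\equiv0$, its zeros have even order. After changing the section we have $P=a^2$, and we put $b=R/a$. If $P\equiv0$, we change the section so that $Q=1$, and put $a=0$, $b=1$. Equation~\eqref{eq:w} is the curvature equation of $\HH^2$.
\end{proof}

Now we state two facts about equation~\eqref{eq:w}.

\begin{lemma}\label{lem:dir}
Let $a,b$ be holomorphic near a compact smoothly bounded set $D$. For any smooth boundary values, \eqref{eq:w} has a unique solution $w$ on $D$, and $w$ depends smoothly on $a$, $b$ and the boundary values. If $\tilde w$ is any smooth function and
\[
\Res=\Delta\tilde w-|a|^4e^{2\tilde w}+|b|^4e^{-2\tilde w},
\]
then $\Delta|w-\tilde w|\geq-|\Res|$ in the weak sense.
\end{lemma}
\begin{proof}
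The right hand side of \eqref{eq:w} is nondecreasing in $w$. This gives the inequality, uniqueness, and the invertibility of the linearized problem. For existence, let $\tilde w$ have the given boundary values and solve $\Delta\phi=-|\Res|$, $\phi|_{\partial D}=0$. Then $\tilde w\pm\phi$ are a supersolution and a subsolution.
\end{proof}

Where $ab\neq0$, let $\omega=w-\log|b/a|$ and $d\zeta=ab\,\theta$. By \eqref{eq:gauge}, the data can be locally written as $(1,1,\omega)$ with respect to $d\zeta$. The new frame is $F$ rotated by the angle $\arg(a/b)$, and in it
\begin{equation}\label{eq:flat}
\tau=e^\omega d\zeta-e^{-\omega}d\bar\zeta,\qquad \varpi=*d\omega .
\end{equation}
The induced metric is $4\cosh^2\omega\,|d\zeta|^2$. The following estimate is well known, cf.~\cite{Mi,HR}.

\begin{lemma}\label{lem:decay}
Suppose the closed ball of center $p$ and radius $R$, for the flat metric $|d\zeta|^2$, is a compact subset of $U\cap\{ab\neq0\}$. Then $|\omega(p)|$ is bounded by a constant depending only on $R$. If $R\geq1$, then $|\omega|+|\nabla\omega|+|\nabla^2\omega|\leq Ce^{-R}$ at $p$, in the flat metric, with $C$ universal.
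\end{lemma}
\begin{proof}
Pull back to a Euclidean disk of radius $R$. There $\Delta\omega=2\sinh2\omega$, so $\Delta|\omega|\geq e^{2|\omega|}-1$. The first statement is the Keller--Osserman estimate for this inequality. It bounds $|\omega|$ on the disk of radius $R-1/2$. Since also $\Delta|\omega|\geq4|\omega|$, comparison with the radial solution of $\Delta\phi=4\phi$ gives $|\omega|\leq Ce^{-R}$ on the disk of radius $1/4$. Elliptic estimates give the rest.
\end{proof}

The essential point is that these bounds do not depend on the boundary values of $w$.

If $b\equiv0$, then $h$ is constant and $f$ is holomorphic. On a compact set, $X$ is then the composition of $f$ with a horizontal disk, with data $(1,0,w_0)$. Replacing these by data $(1,\varepsilon,w_\varepsilon)$, given by Lemma~\ref{lem:dir}, we obtain a nearby immersion with $b\not\equiv0$. \emph{From now on we assume $b\not\equiv0$ on each component.} All our approximations preserve this condition.

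\section{The period problem}

For a tangent vector $e$ of $M$, the map
\begin{equation}\label{eq:hopf}
(a,b)\longmapsto\big(\tau(e),\,2\re(ab\,\theta(e))\big)
\end{equation}
is, after a linear change of variables, the Hopf map $(a,b)\mapsto(a^2-\bar b^2,2\re ab)$. This is a circle bundle $\C^2\setminus\{0\}\to\R^3\setminus\{0\}$. Moreover, the restriction of $\varpi$ to a curve is the normal derivative of $w$. So, as long as we do not impose any differential equation, the restriction of $\Psi$ to a curve can be varied freely.

\begin{lemma}\label{lem:spray}
Let $(a,b,w)$ be Weierstrass data near a domain $K$, with trivial periods. There are loops $C_1,\dots,C_l\subset\inte K$ that freely generate $\pi_1(K)$, and a smooth family of data $(a_t,b,w_t)$ near $K$, for $t$ near $0$ in $\R^{4l}$, such that:
\begin{enumerate}[(i)]
\item $(a_0,w_0)=(a,w)$, and $a_t=a$ at the zeros of $b$ in $K$;
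\item the map $\Pi(t)\in\G^l$, given by the periods along the $C_j$, is a local diffeomorphism at $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the loops disjoint except for their base point, avoiding the zeros of $b$, and so that their union $C$ is a deformation retract of $K$. Let $D$ be a slightly larger domain.

Consider variations $(\dot a,\,b\dot g,\,\dot w)$ of the data, with $\dot a,\dot g$ continuous on $C$ and $\dot w$ smooth on $D$. The period along $C_j$ varies by $\int_{C_j}\mathrm{Ad}_F\dot\Psi$. By the remark above, $\dot\Psi$ can be chosen arbitrarily on a small subarc of $C_j$, and zero on the rest of $C$. So there are $4l$ variations whose effects on the periods form a basis of the Lie algebra of $\G^l$. This remains true if, on $C$, we change $\dot a$, $\dot g$ and the $1$-jet of $\dot w$ by uniformly small amounts.

By Mergelyan's theorem we can take $\dot a,\dot g$ holomorphic near $D$ and zero at the zeros of $b$ in $K$. The linearization of \eqref{eq:w} has the form $(\Delta-V)\dot w=S$, where $V\geq0$ and $S$ is determined by $\dot a,\dot g$. Let $U$ be a thin neighborhood of $C$, and solve
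\[
(\Delta-V)v=1_U\big(S-(\Delta-V)\dot w\big),\qquad v|_{\partial D}=0 .
\]
Then $v$ is small in $W^{2,3}$, hence in $C^1$, and $\dot w+v$ solves the linearized equation near $C$. The theorem of Lax and Malgrange~\cite{La,Ma} says that a solution of $(\Delta-V)\phi=0$ near a Runge compact set is a limit, with all derivatives, of global solutions. Apply it to the difference between $\dot w+v$ and a particular solution near $D$. We can therefore assume that $\dot w$ solves the linearized equation on $D$.

By \eqref{eq:gauge}, the variation $(\dot a+a\dot g,\,0,\,\dot w-2\re\dot g)$ also solves the linearized equation, and has the same effect on the periods. Call $(\dot a_j,0,\dot w_j)$ the $4l$ variations so obtained. Put $a_t=a+\sum t_j\dot a_j$, and let $w_t$ solve \eqref{eq:w} on $D$ with boundary values $w+\sum t_j\dot w_j$.
\end{proof}

We will always use this lemma in the same way. We fix a small $\delta>0$, and apply some construction to all the data with $|t|\leq\delta$, continuously in $t$. If the new period map is uniformly close enough to $\Pi$, Brouwer's theorem gives a $t$ for which the new periods are trivial. We refer to this as \emph{correcting the periods}. Here is a first example.

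\begin{lemma}\label{lem:branch}
Weierstrass data with trivial periods near a domain $K$ can be smoothly approximated on $K$ by data with trivial periods and no branch points.
\end{lemma}
\begin{proof}
Replace $a_t$ by $a_t+\varepsilon$, with $\varepsilon\neq0$ small. Solve \eqref{eq:w} with the boundary values of $w_t$ on a slightly larger domain, and correct the periods. By (i), $a_t+\varepsilon$ does not vanish at the zeros of $b$ in $K$.
\end{proof}

\begin{lemma}\label{lem:arcs}
Let $K$ be a finite union of disjoint domains. Let $\Gamma_1,\dots,\Gamma_k$ be disjoint smooth arcs outside $K$, attached transversally to $\partial K$ at their endpoints, and let $S=K\cup\bigcup\Gamma_i$. Let $X$ be a conformal minimal immersion near $K$, extended to each $\Gamma_i$ as a regular curve. Then $X$ is a uniform limit on $S$ of conformal minimal immersions defined near $S$.
\end{lemma}
\begin{proof}
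We may replace $M$ by a regular neighborhood of $S$. Extend the frame $F$ along the arcs. Let $K^+$ be a small compact neighborhood of $K$ on which the families of Lemma~\ref{lem:spray}, one for each component, are defined. Prolong $\Gamma_i$ inside $K$ to a path $\Lambda_i$ whose ends are base points of components of $K$. Let $g_i^0\in\G$ be the transport of $F$ along $\Lambda_i$.

For $(t,g)$ near $(0,g^0)$, extend the form $\Psi$ of $(a_t,b,w_t)$ from $K^+$ to the arcs, continuously in $(t,g)$, so that its transport along $\Lambda_i$ is $g_i$. For $(0,g^0)$ we use $F^{-1}dF$. Extend $w_t$ smoothly to a fixed compact neighborhood $D$ of $K^+\cup S$, with the normal derivative along the arcs prescribed by $\Psi$. Lifting through the circle bundle \eqref{eq:hopf}, extend $a_t,b$ continuously along the arcs so that they give the other components of $\Psi$. We have a family of triples $(a,b,w)$ which are Weierstrass data on $K^+$. For this family the map
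\[
(t,g)\longmapsto(\text{periods in }K,\ \text{transports along the }\Lambda_i)=(\Pi(t),g)
\]
is a local diffeomorphism.

Approximate $a,b$ on $K^+\cup S$ by holomorphic functions $a',b'$, continuously in $(t,g)$. Let $U$ be the union of $K^+$ and a neighborhood of the arcs, so thin that $a',b'$ are bounded on $U$ independently of the approximation. Solve
\[
\Delta v=1_U\left(|a'|^4e^{2(w+v)}-|b'|^4e^{-2(w+v)}-\Delta w\right),\qquad v|_{\partial D}=0 .
\]
The proof of Lemma~\ref{lem:dir} applies to this problem. For $v=0$, the right hand side is uniformly small on $K^+$ and bounded on $U\setminus K^+$, which has small area. So it is small in $L^3$. Hence $v$ is uniformly small, and then small in $W^{2,3}$ and in $C^1$.

Thus $(a',b',w+v)$ are Weierstrass data near $S$, without branch points on $S$, and their form $\Psi$ is close to the previous one on $S$. By Brouwer's theorem there is a parameter $(t,g)$, close to $(0,g^0)$, for which the periods in $K$ are trivial and the transports are the $g_i^0$. This gives the immersion.
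\end{proof}

\section{A family of minimal disks attached to the boundary}\label{sec:disks}

Let $K$ be a domain and $\gamma=\partial K$. Around each component of $\gamma$ take an annulus $A$ with a coordinate $z$ such that $K\cap A=\{|z|\leq1\}$. All components are treated at once, and we write as if there were only one. In $A$ we compute with $\theta=dz$, and we put $\xi=z/|z|\in\gamma$. Fix $r_0<1$ close to $1$. Let $\chi$ be a cutoff function that equals $1$ for $|z|\geq r_0$, and vanishes near the inner edge of $A$ and on $K\setminus A$.

Let $a,b$ be holomorphic on $K\cup A$. Let $w$ be a smooth function that solves \eqref{eq:w} on $K$. Let $\alpha,\beta$ be holomorphic on $A$, and fix $\rho\geq1$. Suppose that for each $\xi\in\gamma$ we have Weierstrass data
\[
\big(\alpha(\xi),\beta(\xi),W_\xi(u)\big),\qquad W_\xi(0)=w(\xi),
\]
on the disk $|u|\leq2\rho$ with respect to $du$, depending smoothly on $\xi$. We call these the \emph{models}. Let $\Psi_\xi$ and $F_\xi$ be their forms and frames, with $F_\xi(0)=\mathrm{id}$.

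For a large odd integer $m=2N+1$, put $u=z^m$ and $K_\rho=K\cup\{|u|\leq\rho\}$. Shrinking $A$ slightly, there are holomorphic functions on $K\cup A$ of the form
\begin{equation}\label{eq:am}
a_m=a+\chi\sqrt m\,z^N\alpha+O(q^m),\qquad b_m=b+\chi\sqrt m\,z^N\beta+O(q^m).
\end{equation}
Here and below, $q$ denotes a constant less than $1$. Indeed, the $\bar\partial$ of the middle terms is supported in $|z|\leq r_0$, so it is $O(q^m)$, and we correct it with a fixed bounded linear solution operator for $\bar\partial$. Define
\[
\tilde w_m=w+\chi\,\big(W_\xi(u)-W_\xi(0)\big).
\]
To compare frames, we integrate along fixed paths of bounded length in $\inte K$, from a base point to the circle $|z|=r_0$, and then along the radii. This makes sense whether or not the periods are trivial.

\begin{lemma}\label{lem:layer}
Let $a_m,b_m$ be any holomorphic functions satisfying \eqref{eq:am}. Let $w_m$ solve \eqref{eq:w} for $a_m,b_m$ on $K_{2\rho}$, with $|w_m-\tilde w_m|\leq m^{-1/4}$ on $\partial K_{2\rho}$. Then, as $m\to\infty$:
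\begin{enumerate}[(i)]
\item $w_m-\tilde w_m\to0$ uniformly, and $(a_m,b_m,w_m)\to(a,b,w)$ smoothly on compact subsets of $\inte K$;
\item the frames satisfy $F_m(z)=F(z)F_\xi(u)+o(1)$, uniformly for $|z|\geq r_0$, $|u|\leq\rho$.
\end{enumerate}
The convergence is uniform over compact families of data and models.
\end{lemma}
\begin{proof}
First we estimate the error $\Res$ of $\tilde w_m$. Where $\chi=1$, $|z|^N$ is comparable to $|u|^{1/2}$, and $m\big||z|-1\big|\leq C\big|\log|u|\big|$. Also
\begin{equation}\label{eq:two}
\tilde w_m=w+O(|u|)=W_\xi(u)+O\big(\big||z|-1\big|\big),\qquad \alpha(z)=\alpha(\xi)+O\big(\big||z|-1\big|\big).
\end{equation}
Therefore, up to terms $O(q^m)$,
\begin{align*}
|a_m|^4e^{2\tilde w_m}&=|a|^4e^{2w}+m^2|z|^{4N}|\alpha(\xi)|^4e^{2W_\xi(u)}+O(m^{3/2}|u|^{1/2}),\\
\Delta\tilde w_m&=\Delta w+m^2|z|^{4N}(\Delta_uW_\xi)(u)+O(m|u|),
\end{align*}
and similarly for $|b_m|^4e^{-2\tilde w_m}$. The main terms cancel, by the equations of $w$ and $W_\xi$. Outside $K$ the error of $w$ is bounded and $|u|\geq1$. So on $K_{2\rho}$,
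\begin{equation}\label{eq:res}
|\Res|\leq\Lambda\,m^{3/2}\chi|u|^{1/2}+O(q^m),
\end{equation}
with $\Lambda$ independent of $m$.

Let $v=w_m-\tilde w_m$. We have $\Delta|u|^{1/2}=\frac{m^2}{4|z|^2}|u|^{1/2}$. By Lemma~\ref{lem:dir}, the Laplacian of $|v|+C\Lambda m^{-1/2}\chi|u|^{1/2}$ is at least $-O(q^m)$. The maximum principle gives
\begin{equation}\label{eq:sup}
\sup_{K_{2\rho}}|v|\leq\sup_{\partial K_{2\rho}}|v|+C\Lambda\rho^{1/2}m^{-1/2}+O(q^m).
\end{equation}
Thus $|v|\leq Cm^{-1/4}$, and (i) follows by elliptic regularity.

Consider a point with $|z|\geq r_0$ and $|u|\leq\rho$. Its distance $d$ to $\partial K_{2\rho}$ is at least $c/m$. On the disk of radius $d/2$ around it,
\[
|\Delta v|\leq|\Res|+C(1+m^2|u|^2)|v|\leq Cm^{-1/4}\big(1+m^2e^{-cmd}\big).
\]
The interior gradient estimate gives $|\nabla v|\leq Cm^{-1/4}(d^{-1}+m^2d\,e^{-cmd})$. Hence the integral of $|\nabla v|$ along a radius is $O(m^{-1/4}\log m)$.

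Since $du=mz^{2N}dz$, it follows from \eqref{eq:am} and \eqref{eq:two} that, along each radius, the form $\Psi_m$ differs from $\Psi+u^*\Psi_\xi$ by at most
\[
C\Big(m^{1/2}|u|^{1/2}+m|u|\,\big||z|-1\big|+m^{-1/4}(1+m|u|)+|\nabla v|\Big).
\]
The integral of this expression tends to $0$. The logarithmic derivative of $F(z)F_\xi(u)$ along the radius is $\Psi+u^*\Psi_\xi+O(|u|)$, and its $L^1$ norm is bounded. Gronwall's lemma gives (ii).
\end{proof}

We will use models that depend on one real variable. Let $X$ be a conformal minimal immersion near $K$, with data $(a,b,w)$ and frame $F$. Let $\alpha,\beta,\kappa$ be smooth functions on $\gamma$, with $(\alpha,\beta)\neq(0,0)$ and $|\kappa|=1$, and let $k\in\R$. Assume that for each $\xi\in\gamma$ the solution of
\begin{equation}\label{eq:ode}
V_\xi''=|\alpha(\xi)|^4e^{2V_\xi}-|\beta(\xi)|^4e^{-2V_\xi},\qquad V_\xi(0)=w(\xi),\quad V_\xi'(0)=k,
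\end{equation}
exists on $[-2,2]$. Put $W_\xi(u)=V_\xi(\re(\kappa(\xi)u))$ and $Y_\xi(u)=F(\xi)F_\xi(u)\cdot O$. So $Y_\xi$ is a minimal disk centered at $X(\xi)$. Let $\mu>0$ be the minimum of the conformal factors $\lambda_\xi(u)$ of these disks, for $\xi\in\gamma$ and $|u|\leq1$.

\begin{proposition}\label{prop:RH}
Given $\varepsilon>0$, a compact set $L\subset\inte K$ and $p_0\in\inte K$, there is a conformal minimal immersion $X'$ near $K$ such that:
\begin{enumerate}[(i)]
\item $X'$ is $\varepsilon$-close to $X$ in $C^1(L)$;
\item for $p\in K$, $X'(p)$ is $\varepsilon$-close to $X(p)$ or to some $Y_\xi(u)$ with $|u|\leq1$;
\item for $\xi\in\gamma$, $X'(\xi)$ is $\varepsilon$-close to some $Y_\xi(u)$ with $|u|=1$;
\item the intrinsic distances satisfy $\dist_{X'}(p_0,\gamma)\geq\dist_X(p_0,\gamma)+\mu/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take the family of Lemma~\ref{lem:spray}, with $|t|\leq\delta$. Replace $\alpha,\beta$ by nearby Laurent polynomials in $z$, and use $w_t(\xi)$ as the initial value in \eqref{eq:ode}. The models change as little as we wish. Let $\rho=1$, and let $w_m$ solve \eqref{eq:w} on $K_2$ with boundary values $\tilde w_m$. For $m$ large, Lemma~\ref{lem:layer}(i) allows us to correct the periods.

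Lemma~\ref{lem:layer} now gives (i), (ii) and (iii). For (ii), observe that either $|u|$ is small, and $F_\xi(u)$ is near the identity, or $z$ is near $\xi$.

For (iv), choose a compact subset of $\inte K$ such that every path from $p_0$ leaving it has $X$-length almost $\dist_X(p_0,\gamma)$. On this set the new metric is close to the old one. A path to $\gamma$ must afterwards cross the annulus $1/4\leq|u|\leq1$. There the new length element is $(\lambda_\xi(u)+o(1))|du|$, so the crossing has length almost $3\mu/4$ at least. Finally, remove the branch points by Lemma~\ref{lem:branch}.
\end{proof}

Fix $o\in\HH^2$, and let $\Omega_r=\{x\in\HH^2\ |\ d(x,o)>r\}$.

\begin{lemma}\label{lem:push}
Let $X=(f,h)$ be a conformal minimal immersion near $K$, and $L\subset\inte K$ a compact set. Suppose $f(\overline{K\setminus L})\subset\Omega_r$, with $r\geq1$. For any $r'$, $X$ can be approximated in $C^1(L)$ by conformal minimal immersions $(f',h')$ near $K$ such that $f'(\overline{K\setminus L})\subset\Omega_r$ and $f'(\gamma)\subset\Omega_{r'}$.
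\end{lemma}
\begin{proof}
Let $\kappa(\xi)$ be the unit vector at $f(\xi)$ pointing away from $o$, written in the frame $F(\xi)$. For a small $\rho_0>0$, take
\[
\alpha=\sqrt{\rho_0}\,\kappa\,e^{-w/2},\qquad \beta=\sqrt{\rho_0}\,e^{w/2},\qquad k=\rho_0 .
\]
Write $\rho_0\kappa u=x+iy$. Then $W_\xi=w(\xi)+V(x)$, where $V''=2\sinh2V$, $V(0)=0$, $V'(0)=1$. The model has
\[
\tau=\kappa\,(2\sinh V\,dx+2i\cosh V\,dy),\qquad \varpi=V'\,dy .
\]
So, in normal coordinates at $f(\xi)$, the projection $f_\xi$ of $Y_\xi$ is $\kappa\,(2iy+x^2-y^2)$, up to terms of third order. Let $r_\xi=d(f(\xi),o)\geq1$. The hyperbolic law of cosines gives
\[
\frac{\cosh d(f_\xi(u),o)}{\cosh r_\xi}=1+2y^2+(x^2-y^2)\tanh r_\xi+O(|x+iy|^3),
\]
with a universal constant. Since $3/4<\tanh r_\xi<1$, we can fix a universal $\rho_0$ so that this quotient is at least $1+\frac12\rho_0^2|u|^2$ for $|u|\leq1$.

Apply Proposition~\ref{prop:RH}. The image of $\overline{K\setminus L}$ stays in $\Omega_r$, and the minimum of $\cosh d(f,o)$ on $\gamma$ is multiplied by at least $1+\rho_0^2/4$. Repeat this finitely many times.
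\end{proof}

\begin{lemma}\label{lem:long}
A conformal minimal immersion $X$ near $K$ can be uniformly approximated on $K$ by conformal minimal immersions $X'$ near $K$ with $\dist_{X'}(p_0,\gamma)$ arbitrarily large.
\end{lemma}
\begin{proof}
We follow the Pythagorean argument of~\cite{Na,ADFL}. Fix a small $\eta>0$ and let $X_0=X$. Suppose $X_j$ is constructed, with $\delta_j=\max_\gamma d(X_j,X)\leq1$. The field $\exp^{-1}_{X_j(\xi)}X(\xi)$ along $\gamma$ is $\eta$-close to a smooth field without zeros. Let $n(\xi)$ be the direction of the latter, written in the frame of $X_j$. Lift $n$ through the Hopf fibration:
\[
n=(-2\alpha_0\bar\beta_0,\ |\alpha_0|^2-|\beta_0|^2),\qquad |\alpha_0|^2+|\beta_0|^2=1 .
\]
With $w$ the function of $X_j$, take $\alpha=\sqrt\eta\,\alpha_0e^{-w/2}$, $\beta=\sqrt\eta\,\beta_0e^{w/2}$, $\kappa=1$ and $k=0$. Then $W_\xi-w(\xi)$ is $O(\eta^2)$ in $C^1$. In normal coordinates at $X_j(\xi)$,
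\[
Y_\xi(u)=\eta\,\big(\alpha_0^2u-\bar\beta_0^2\bar u,\ 2\re(\alpha_0\beta_0u)\big)+O(\eta^2).
\]
The linear part is $\eta$ times an isometry of $\C$ onto $n^\perp$. By Taylor's formula, $d(Y_\xi(u),X(\xi))^2\leq\delta_j^2+C\eta^2$, with $C$ universal. Proposition~\ref{prop:RH} gives $X_{j+1}$ with
\[
\delta_{j+1}^2\leq\delta_j^2+2C\eta^2,\qquad \dist_{X_{j+1}}(p_0,\gamma)\geq\dist_{X_j}(p_0,\gamma)+\eta/3 .
\]
After $J=\lfloor\eta^{-3/2}\rfloor$ steps, $\delta_J^2\leq2C\eta^{1/2}$ and the distance to $\gamma$ is at least $J\eta/3$. The distance between two harmonic maps into $\HR$ is subharmonic~\cite{SY}, so $d(X_J,X)\leq\delta_J$ on all of $K$. Now let $\eta\to0$.
\end{proof}

\section{Extension across an annulus}\label{sec:wall}

In this section $K\subset K'\subset K''$ are domains, each in the interior of the next, and $K''\setminus\inte K$ is a union of annuli joining $\gamma=\partial K$ to $\partial K''$. We choose $z$ to map each of these annuli onto a round annulus $\{1\leq|z|\leq r_2\}$. It extends across the boundary by reflection. The models will now be entire vertical planes.

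Let $X$ be a conformal minimal immersion near $K$, and $\kappa$ a smooth function on $\gamma$ with $|\kappa|=1$. Take the family $(a_t,b,w_t)$, $|t|\leq\delta$, of Lemma~\ref{lem:spray}, and make three modifications.
\begin{itemize}
\item Write $\kappa=z^\ell e^{i\varphi}$ on $\gamma$. Let $P_t(z)$ be a partial sum, of fixed high order, of the Fourier series of $i\varphi-w_t$ on $\gamma$. Put $\sigma=z^\ell e^{P_t}$. This function is holomorphic and without zeros on $\C^*$, and is close to $\kappa e^{-w_t}$ on $\gamma$.
\item Approximate $a_t$ and $b$ near $K$ by functions holomorphic near $K''$, keeping $b$ independent of $t$.
\item Replace $w_t$ by the solution of \eqref{eq:w} on $K$ with boundary values $-\log|\sigma|$, extended smoothly across $\gamma$.
\end{itemize}
The new family is continuous in $t$, and as close as we wish to the old one on $K$. We denote it by $(a,b,w)$, omitting $t$. Since $w=-\log|\sigma|$ on $\gamma$,
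\[
\alpha=\sigma,\qquad\beta=1,\qquad W_\xi\equiv w(\xi)
\]
are models defined for all $u\in\C$, and $\tilde w_m=w$. They have
\begin{equation}\label{eq:plane}
\tau=\frac{\sigma(\xi)}{|\sigma(\xi)|}\;2i\im\big(\sigma(\xi)\,du\big),\qquad\varpi=0 .
\end{equation}

\begin{lemma}\label{lem:wall}
Let $a_m,b_m$ satisfy \eqref{eq:am} on $K''$ for these models, and let $w_m$ be {\em any} solution of \eqref{eq:w} for $a_m,b_m$ on $K''$. For $m$ large,
\begin{equation}\label{eq:tail}
|\omega_m|+|\nabla\omega_m|\leq Ce^{-c|u|}\qquad\mbox{on }K'\cap\{|u|\geq2\},
\end{equation}
in the flat metric $|a_mb_m\,dz|^2$. Moreover, for each fixed $\rho$, the hypothesis of Lemma~\ref{lem:layer} holds for $m$ large. All this is uniform in $t$ and in the choice of $w_m$.
\end{lemma}
\begin{proof}
On $1\leq|z|\leq r_2$ we have
\begin{equation}\label{eq:big}
a_m=\sqrt m\,z^N\sigma\,\big(1+O(m^{-1/2})\big),\qquad b_m=\sqrt m\,z^N\big(1+O(m^{-1/2})\big).
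\end{equation}
Around a point of $K'$ with $|u|\geq2$, take the $z$-disk of radius $1/(10m)$. It lies in this annulus, and on it $|a_mb_m|\geq cm|u|$. So it contains a flat ball of radius $c|u|$, with a smaller $c$. Lemma~\ref{lem:decay} gives \eqref{eq:tail}.

Let $\rho_m=(\log m)^2$. On the circle $|u|=2\rho_m$, \eqref{eq:tail} and \eqref{eq:big} give
\[
w_m=\log|b_m/a_m|+O(m^{-1})=-\log|\sigma|+O(m^{-1/2})=w+O(m^{-1/2}).
\]
As $W_\xi$ is constant, the errors in the proof of \eqref{eq:res} are at most
\[
C\Big(m^{1/2}|u|^{1/2}+m^{3/2}|u|^{3/2}+m|u|^2\big|\log|u|\big|\Big)+O(q^m).
\]
So \eqref{eq:res} holds on $K_{2\rho_m}$ with $\Lambda=C\rho_m^2$. By \eqref{eq:sup}, $|w_m-w|\leq Cm^{-1/2}(\log m)^5$ on $K_{2\rho_m}$. This is less than $m^{-1/4}$ for $m$ large.
\end{proof}

Take for $w_m$ the solution with zero boundary values on $\partial K''$, and correct the periods. As $K''$ retracts onto $K$, we obtain a branched conformal minimal immersion of $K''$ that approximates $X$ in the interior of $K$. Next we see where the annulus goes.

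\begin{proposition}\label{prop:collar}
Let $X=(f,h)$ be a conformal minimal immersion near $K$, and $L\subset\inte K$ a compact set. Suppose $f(\overline{K\setminus L})\subset\Omega_r$, with $r>0$. Then $X$ can be approximated in $C^1(L)$ by conformal minimal immersions $(f',h')$ near $K'$ such that $f'(\overline{K'\setminus L})\subset\Omega_r$.
\end{proposition}
\begin{proof}
Let $\kappa$ be the direction pointing away from $o$, as in Lemma~\ref{lem:push}, and let $(f_m,h_m)$ be the map just constructed. We only need the $PSU(1,1)$ part of the frames, which we regard as matrices in $SO(2,1)$. Let $B(s)$ be the translation of length $s$ along the imaginary axis; its norm is $e^{|s|}$. Let $\hat F(\xi)$ be the frame $F(\xi)$ rotated by the angle $\arg\sigma(\xi)$.

By \eqref{eq:plane}, the model at $\xi$ projects onto the geodesic $s\mapsto\hat F(\xi)B(s)\cdot0$. This geodesic is almost tangent at $s=0$ to a circle centered at $o$. So, if $\delta$ and the three modifications are small enough, there is $r_1>r$ with
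\begin{equation}\label{eq:pyth}
\cosh d\big(\hat F(\xi)B(s)\cdot0,\,o\big)\geq\cosh r_1\cosh s\qquad\mbox{for all }\xi\in\gamma,\ s\in\R .
\end{equation}
For any fixed $\rho$ and $m$ large, Lemma~\ref{lem:layer} then gives $f_m(\overline{K_\rho\setminus L})\subset\Omega_r$.

It remains to consider a point $p\in K'$ with $|u(p)|>\rho$. Take the sector
\[
T=\big\{1\leq|z|\leq|z(p)|,\ \ |\arg z-\arg z(p)|\leq C_1/m\big\}.
\]
By \eqref{eq:big}, $a_mb_m=(\sigma z^m)'(1+O(m^{-1/2}))$ on $T$. Integrating along the unit circle and then along the radii, we find a primitive $\zeta$ of $a_mb_m\,dz$ on $T$ with
\[
\zeta=\sigma z^m\big(1+O(m^{-1/2})\big),\qquad z\zeta'/\zeta=m\big(1+O(m^{-1/2})\big).
\]
Follow the curve $\arg\zeta=\mbox{const}$ from $p$, with $|\zeta|$ decreasing. Along it $|z|$ decreases, and $m\arg z+\arg\sigma$ is constant up to $O(m^{-1/2})$. If $C_1$ exceeds the oscillation of $\arg\sigma$ on $T$ by at least $1$, the curve stays in $T$. It reaches a point $p_1$ with $|u(p_1)|=\rho$. Let $\xi_1=z(p_1)/|z(p_1)|$, $s_1=2\im\zeta(p_1)$ and $s=2\im\zeta(p)$.

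Let $E$ be the frame of $f_m$ in which \eqref{eq:flat} holds. By Lemma~\ref{lem:layer}(ii), \eqref{eq:plane} and \eqref{eq:big},
\[
E(p_1)=\hat F(\xi_1)\big(B(s_1)+o(1)\big).
\]
By \eqref{eq:flat} and \eqref{eq:tail}, along the curve from $p_1$ to $p$ the form $E^{-1}dE$ differs from $B'(0)\,d(2\im\zeta)$ by a form of $L^1$ norm at most $Ce^{-c\rho}$. The curve is a radial segment in the $\zeta$-plane. So $\im\zeta$ is monotone on it, and $|s|=|s_1|+|s-s_1|$. Gronwall's lemma gives
\[
\big\|E(p_1)^{-1}E(p)-B(s-s_1)\big\|\leq Ce^{-c\rho}e^{|s-s_1|}.
\]
Hence
\[
\big\|E(p)-\hat F(\xi_1)B(s)\big\|\leq\big(Ce^{-c\rho}+o(1)\big)e^{|s|}.
\]
The function $\cosh d(\cdot,o)$ is linear in the hyperboloid model. By \eqref{eq:pyth},
\[
\cosh d(f_m(p),o)\geq\big(\cosh r_1-Ce^{-c\rho}-o(1)\big)\cosh s .
\]
The constants do not depend on $p$, $\rho$ or $m$. Choosing first $\rho$ and then $m$ large, we get $f_m(p)\in\Omega_r$. We finish by applying Lemma~\ref{lem:branch} on $K'$.
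\end{proof}

\section{Approximation by complete minimal surfaces}

\begin{theorem}\label{th:proper}
Let $M$ be an open Riemann surface, $K\subset M$ a compact Runge set, and $X$ a conformal minimal immersion in $\HR$ defined near $K$. Then $X$ is a uniform limit on $K$ of conformal minimal immersions $(f,h):M\to\HR$ such that $f:M\to\HH^2$ is proper.

In particular, every open Riemann surface is conformal to a properly immersed minimal surface of $\HR$, and admits a proper harmonic map to $\HH^2$.
\end{theorem}
\begin{proof}
Enlarge $K$ to a finite union of domains that is still Runge. Join its components by a tree of arcs and apply Lemma~\ref{lem:arcs}. So we can assume that $K$ lies in the interior of a Runge domain $M_1$, and that $X=X_1=(f_1,h_1)$ is defined near $M_1$. Choose $o$ so that $f_1(M_1)\subset\Omega_1$. Take an exhaustion of $M$ by Runge domains $M_n\subset\inte M_{n+1}$.

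Suppose $X_n$ is defined near $M_n$, with $f_n(\partial M_n)\subset\Omega_n$. Since $M_n$ is Runge, we can attach finitely many disjoint arcs to it so that $M_{n+1}$ is obtained from a regular neighborhood of the union by adding annuli along the boundary. As $\Omega_n$ is connected, we can extend $X_n$ to the arcs as regular curves in $\Omega_n\times\R$. Lemma~\ref{lem:arcs} gives an approximation on a thin regular neighborhood $M_n'$, such that $\overline{M_n'\setminus M_n}$ projects into $\Omega_n$.

Now apply Proposition~\ref{prop:collar} to the domains $M_n'\subset M_{n+1}$, and then Lemma~\ref{lem:push} to $M_{n+1}$, both with $L=M_n$. We obtain $X_{n+1}$ near $M_{n+1}$, as close as we wish to $X_n$ on $M_n$, with
\[
f_{n+1}(\overline{M_{n+1}\setminus M_n})\subset\Omega_n,\qquad f_{n+1}(\partial M_{n+1})\subset\Omega_{n+1}.
\]
Uniform convergence of harmonic maps into $\HR$ implies smooth convergence in the interior. So, if the errors decrease fast enough, the $X_n$ converge to a conformal minimal immersion $(f,h)$ of $M$. It is close to $X$ on $K$ and satisfies $f(M_{n+1}\setminus M_n)\subset\Omega_n$ for all $n$. Hence $f$ is proper.

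For the last statement, start with a small disk of $M$ mapped conformally into a vertical plane.
\end{proof}

\begin{theorem}\label{th:ftc}
Let $M=\overline M\setminus P$, where $\overline M$ is a compact Riemann surface and $P$ is a nonempty finite set. Let $K\subset M$ be a compact Runge set, and $X$ a conformal minimal immersion in $\HR$ defined near $K$. Then $X$ is a uniform limit on $K$ of complete conformal minimal immersions $M\to\HR$ of finite total curvature.

In particular, every such $M$ is the conformal type of a complete minimal surface of finite total curvature in $\HR$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:arcs}, we can assume that $K$ is a domain whose complement is a union of punctured disks, and it suffices to approximate on compact subsets of $\inte K$. Moving $\gamma=\partial K$ slightly, we can assume that $b$ has no zeros on $\gamma$, and that $a$ either has no zeros on $\gamma$ or is identically zero. Use the construction of Section~\ref{sec:wall}, with $\kappa=-\frac{a/b}{|a/b|}$ on $\gamma$, or $\kappa=1$ if $a\equiv0$. Then $a-\sigma b\neq0$ near $\gamma$, for $|t|\leq\delta$.

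For $m$ large, functions satisfying \eqref{eq:am} have no common zero in $K''$. Near $\gamma$ this is because $a_m-\sigma b_m=a-\sigma b+O(q^m)$. Outside $K$ it follows from \eqref{eq:big}. On the rest of $K$ they converge to $a$ and $b$.

Call a function or a $1$-form on $M$ \emph{algebraic} if it is holomorphic on $M$ and meromorphic on $\overline M$. The Runge theorem with interpolation holds for algebraic functions~\cite{Ro}. It then holds for algebraic $1$-forms, since finitely many of them generate all holomorphic $1$-forms on $M$. Note that $b$ and $\beta$ do not depend on $t$. So, within the error allowed in \eqref{eq:am}, we can choose $b_m$ independent of $t$ and with $b_m\theta$ algebraic. The set $Z$ of zeros of $b_m$ in $M\setminus K''$ is finite.

Next choose $a_m$, continuous in $t$, in a finite dimensional space of algebraic functions, with $a_m=1$ on $Z$. Add to it a very small multiple of an algebraic function that vanishes on $Z$ and has poles of sufficiently high order at all points of $P$. Now, for every $t$, the functions $a_m,b_m$ have no common zero in $M$, and $a_mb_m\theta$ has a pole of order at least $2$ at each point of $P$.

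Fix $m$ large. Exhaust $M$ by domains $D_n\supset K''$ that retract onto $K$, and solve \eqref{eq:w} on $D_n$ with zero boundary values. Lemma~\ref{lem:wall} holds for any solution on $K''$. So for each $n$ we can correct the periods, obtaining a parameter $t_n$ and a solution $w^n$ on $D_n$. The corresponding immersion is close to $X$ on the given compact set, uniformly in $n$.

Pass to a subsequence with $t_n\to t$. By Lemma~\ref{lem:decay}, the $w^n$ are bounded on any closed curve that avoids the zeros of the limit function $a_mb_m$. By Lemma~\ref{lem:dir} they are then locally bounded on $M$. A subsequence converges smoothly, and we obtain Weierstrass data on $M$ with trivial periods and no branch points.

Near each puncture the flat metric $|d\zeta|^2=|a_mb_m\theta|^2$ is nonsingular and complete, with quadratic area growth. So the induced metric $4\cosh^2\omega\,|d\zeta|^2$ is complete. Its curvature form is $-\Delta(\log\cosh\omega)$ times the flat area form. This decays exponentially by Lemma~\ref{lem:decay}, so the total curvature is finite.
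\end{proof}

For $M=\C$, Theorem~\ref{th:ftc} says that any minimal disk of $\HR$ is a limit, on compact subsets, of complete minimal planes of finite total curvature. Thus the estimate of~\cite{ERR} has no counterpart for these planes.

\begin{theorem}\label{th:cy}
Let $K$ be a domain in an open Riemann surface, and $X$ a conformal minimal immersion in $\HR$ defined near $K$. Then $X$ is a uniform limit of continuous maps $K\to\HR$ whose restrictions to $\inte K$ are complete conformal minimal immersions.

In particular, the interior of every compact bordered Riemann surface is conformal to a complete minimal surface contained in a ball of $\HR$.
\end{theorem}
\begin{proof}
Fix $p_0\in\inte K$ and put $X_0=X$. By Lemma~\ref{lem:long}, there are conformal minimal immersions $X_n$ near $K$ with
\[
\max_Kd(X_n,X_{n-1})<\varepsilon_n,\qquad\dist_{X_n}(p_0,\partial K)>n,
\]
where $\varepsilon_n$ can be chosen after $X_{n-1}$. Once $X_n$ is given, choose a domain $L_n\subset\inte K$ containing $p_0$ with $\dist_{X_n}(p_0,\partial L_n)>n$, in such a way that the $L_n$ exhaust $\inte K$.

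Let the $\varepsilon_n$ decrease fast enough. Then the $X_n$ converge uniformly on $K$ and smoothly in $\inte K$. The limit is close to $X$, is an immersion on each $L_n$, and satisfies $\dist(p_0,\partial L_n)>n$ for all $n$. Hence it is complete.

A compact bordered Riemann surface is a domain in its double with a point removed. So the last statement follows, with $X$ given by Theorem~\ref{th:proper}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADFL} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and F.J. L\'opez, {\it Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves,} Proc. London Math. Soc., 111, 851--886 (2015).

\bibitem{AF} A. Alarc\'on and F. Forstneri\v c, {\it Null curves and directed immersions of open Riemann surfaces,} Invent. Math., 196, 733--771 (2014).

\bibitem{AFL} A. Alarc\'on, F. Forstneri\v c and F.J. L\'opez, {\it Minimal surfaces from a complex analytic viewpoint,} Springer (2021).

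\bibitem{AL} A. Alarc\'on and F.J. L\'opez, {\it Minimal surfaces in $\R^3$ properly projecting into $\R^2$,} J. Differential Geom., 90, 351--381 (2012).

\bibitem{CIR} J. Castro-Infantes and M. Rodr\'{\i}guez, {\it Minimal surfaces in $\HR$ with finite total curvature and embedded ends,} preprint (arXiv:2609.07885).

\bibitem{CR} P. Collin and H. Rosenberg, {\it Construction of harmonic diffeomorphisms and minimal graphs,} Ann. of Math., 172, 1879--1906 (2010).

\bibitem{Co} B. Coskunuzer, {\it Minimal surfaces with arbitrary topology in $\HR$,} arXiv:1404.0214.

\bibitem{ERR} J.M. Espinar, M.M. Rodr\'{\i}guez and H. Rosenberg, {\it The extrinsic curvature of entire minimal graphs in $\HR$,} arXiv:0903.1371.

\bibitem{HR} L. Hauswirth and H. Rosenberg, {\it Minimal surfaces of finite total curvature in $\HH\times\R$,} Mat. Contemp., 31, 65--80 (2006).

\bibitem{HST} L. Hauswirth, R. Sa Earp and E. Toubiana, {\it Associate and conjugate minimal immersions in $M\times\R$,} Tohoku Math. J., 60, 267--286 (2008).

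\bibitem{La} P.D. Lax, {\it A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations,} Comm. Pure Appl. Math., 9, 747--766 (1956).

\bibitem{Lo} F.J. L\'opez, {\it Uniform approximation by complete minimal surfaces of finite total curvature in $\R^3$,} Trans. Amer. Math. Soc., 366, 6201--6227 (2014).

\bibitem{Ma} B. Malgrange, {\it Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution,} Ann. Inst. Fourier, 6, 271--355 (1956).

\bibitem{MMR} F. Mart\'{\i}n, R. Mazzeo and M.M. Rodr\'{\i}guez, {\it Minimal surfaces with positive genus and finite total curvature in $\HR$,} Geom. Topol., 18, 141--177 (2014).

\bibitem{MR} F. Mart\'{\i}n and M.M. Rodr\'{\i}guez, {\it Non-simply connected minimal planar domains in $\HR$,} Trans. Amer. Math. Soc., 365, 6167--6183 (2013).

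\bibitem{Mi} Y. Minsky, {\it Harmonic maps, length, and energy in Teichm\"uller space,} J. Differential Geom., 35, 151--217 (1992).

\bibitem{MoR} F. Morabito and M.M. Rodr\'{\i}guez, {\it Saddle towers and minimal $k$-noids in $\HR$,} J. Inst. Math. Jussieu, 11, 333--349 (2012).

\bibitem{Na} N. Nadirashvili, {\it Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces,} Invent. Math., 126, 457--465 (1996).

\bibitem{Pi} G.P. Pirola, {\it Algebraic curves and non rigid minimal surfaces in the Euclidean space,} Pacific J. Math., 183, 333--357 (1998).

\bibitem{Ro} H.L. Royden, {\it Function theory on compact Riemann surfaces,} J. Analyse Math., 18, 295--327 (1967).

\bibitem{SY} R. Schoen and S.T. Yau, {\it Lectures on harmonic maps,} International Press (1997).

\end{thebibliography}
\end{document}
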